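\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Contrast independent low-rank approximation and a nearly linear direct solver for planar diffusion problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies direct methods for diffusion problems on planar graphs with arbitrary positive coefficients. Two results are proved. $(i)$ Of two crossing transfer operators of a planar subdomain, at least one has exponentially decaying $n$-widths. The constants are absolute: they do not depend on the coefficients, their contrast, or the graph. $(ii)$ For a planar, symmetric, diagonally dominant $M$-matrix of order $n$ and condition number $\kappa$, the log-determinant and all entries of the inverse on the sparsity pattern can be computed to accuracy $\varepsilon$ in $n\log^{O(1)}(n\kappa/\varepsilon)$ expected operations. This applies in particular to the number of spanning trees and to the effective resistances of all edges of a weighted planar graph. Earlier methods for arbitrary coefficients have a cost that is either superlinear in $n$ by a power or polynomial in $1/\varepsilon$. The proof adapts the layer-by-layer argument behind multiscale spectral generalized finite element methods, with geometric layers replaced by nodal domains of harmonic functions.
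\end{abstract}

\section{Introduction}
Diffusion in heterogeneous two-dimensional media, conduction in planar networks, and many Gaussian models in spatial statistics lead to symmetric $M$-matrices whose graph is planar. Often one needs more than the solution of a linear system. Marginal variances and effective resistances are given by entries of the inverse, while likelihoods and spanning tree counts are determinants \cite{RH}. The standard tool for these quantities is nested dissection \cite{George,LRT,ET}, which takes $O(n^{3/2})$ operations for $n$ unknowns. Fast matrix multiplication with exponent $\omega>2$ lowers this to $O(n^{\omega/2})$ \cite{LRT,AY}, and the best known $\omega$ is about $2.37$. Attempts to reach a nearly linear cost have followed two lines: low-rank compression of the Schur complements, and graph sparsification.

Compression is the basis of fast direct solvers such as \cite{XCGL,HY}. It is justified by the fact that local solutions of an elliptic equation can be approximated by spaces of very small dimension. This was shown for bounded measurable coefficients by Bebendorf and Hackbusch \cite{BH} and by Babu\v{s}ka and Lipton \cite{BL}. Ma, Alber and Scheichl \cite{MAS} proved wavenumber explicit bounds for heterogeneous Helmholtz problems and used the local spaces in a non-iterative domain decomposition method. Their argument inserts a sequence of nested domains, gains a fixed factor across each layer from a Caccioppoli inequality, and multiplies the gains. The rate was improved in \cite{Ma}. The conjectured optimal exponent has recently been established; see \cite{HMP} and the references there. A factorization with rigorous nearly linear cost for uniformly elliptic operators is given in \cite{SSO}.

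These estimates deteriorate with the contrast $W$, the ratio of the largest to the smallest value of the coefficient. In two dimensions, the bound of \cite{HMP} requires $O(\sqrt W\log(1/\varepsilon))$ local functions for accuracy $\varepsilon$. Better results are known for structured coefficients \cite{Beb}. For general coefficients and prescribed subdomains, however, some loss is unavoidable, because many parallel conducting channels transmit many independent modes.

Sparsification is insensitive to the contrast, and it solves a single linear system to high accuracy in nearly linear time \cite{ST,KM,KS}. For entries of the inverse, Schur complements and determinants, it yields running times that are polynomial in $1/\varepsilon$ \cite{SS,DPPR,Chu,GHP}. Thus, for arbitrary weights and an accuracy such as $\varepsilon=n^{-2}$, the best bound known to us is still that of nested dissection. To our knowledge it has been open whether a nearly linear cost is possible.

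Here we show that it is (Theorem~\ref{thm:main}). The reason is that in the plane, many channels in one direction exclude many channels in a crossing direction. To prove this we keep the iteration over layers of \cite{MAS}, but we let the coefficient choose the layers. If a transfer operator has large numerical rank, then some harmonic function has many nodal domains that run across the subdomain. These domains serve as layers for the crossing operator, and vice versa. At each crossing, one of the two operators loses a factor $1/2$. The result is a width estimate with absolute constants (Theorem~\ref{thm:width}). It gives a coefficient-adapted block structure for every Schur complement in the dissection, and this structure can be found in a time nearly proportional to the number of entries.

Three features separate this from earlier compression results. The rank bounds do not involve the contrast, the graph needs no geometric regularity, and the width estimate does not require symmetry. Several ingredients have well-known precedents. Path crossing underlies the total positivity of planar response matrices \cite{CIM,Fomin}. Our block partition is modelled on the divide-and-conquer treatment of Monge matrices in planar shortest path algorithms \cite{SMAWK,FR}. The link between widths and alternating functions is classical \cite{Pinkus}, and we derive it with the maximal volume principle \cite{GT}. The treatment of holes by auxiliary vertices follows \cite{KMS}.

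Section~\ref{sec:2} states the problem and the main result and recalls nested dissection. Section~\ref{sec:3} proves the width estimate and constructs the compressed Schur complements. The solver is described in Section~\ref{sec:4} and analysed in Section~\ref{sec:5}. Section~\ref{sec:6} lists what remains open.

\section{Problem formulation and nested dissection}\label{sec:2}
\subsection{Model diffusion problem}
Let $(V,E)$ be a simple planar graph with $n\ge2$ vertices. Given weights $w_{xy}>0$ on the edges and $q_x\ge0$ on the vertices, consider
\begin{equation}\label{eq:A}
A=\sum_{xy\in E}w_{xy}(e_x-e_y)(e_x-e_y)^{\top}+\diag(q).
\end{equation}
Every symmetric diagonally dominant $M$-matrix with a planar graph has this form. Examples are five-point schemes and linear finite elements on nonobtuse triangulations for $-\mathrm{div}(a\nabla u)$, with any positive scalar $a$. We write $\|\cdot\|$ for the spectral norm and $\preceq$ for the order of symmetric matrices, and we normalize $A$ as follows.

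\begin{assumption}\label{ass}
A number $\kappa\ge1$ is given such that $\kappa^{-1}\Id\preceq A\preceq\Id$.
\end{assumption}

Costs are counted in exact operations on real numbers. The letter $c$ denotes absolute constants, which may change from one occurrence to the next.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold and let $0<\varepsilon\le1/2$. There is a randomized algorithm that computes $\log\det A$, and the entries $(A^{-1})_{xy}$ for all $x=y$ and all $xy\in E$, each with absolute error at most $\varepsilon$. The error bounds always hold, and the expected number of operations is $O(n\log^c(n\kappa/\varepsilon))$.
\end{theorem}

\begin{corollary}\label{cor:trees}
For a connected planar graph with weights in $[1,W]$, the weighted number of spanning trees and the effective resistances of all edges can be computed with relative error $\varepsilon$ in $O(n\log^c(nW/\varepsilon))$ expected operations.
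\end{corollary}

Both statements are proved in Section~\ref{sec:5}.

\subsection{Nested dissection}
A \emph{subdomain} $P$ is a subgraph $(V_P,E_P)$ together with a set $T_P\subset V_P$ of \emph{terminals}, partitioned into nonempty sets $T^1,\dots,T^h$ called \emph{holes}. We require that the graph $P^+$, obtained by adding for each $\alpha$ a vertex $z_\alpha$ adjacent to all of $T^\alpha$, is planar. Fix an embedding of $P^+$. The cyclic order of the edges at $z_\alpha$, cut at any place, orders $T^\alpha$ linearly. An \emph{interval} is a set of consecutive vertices of one hole. For subsets of one hole, $I<J$ means that every vertex of $I$ precedes every vertex of $J$.

\begin{lemma}\label{lem:tree}
In $O(n\log n)$ operations one can construct a binary tree of subdomains, of depth $D=O(\log n)$, whose root is $(V,E)$ without terminals, such that:
\begin{itemize}
\item[(i)] each subdomain has at most $D$ holes, and each leaf has $O(1)$ vertices;
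\item[(ii)] if $P$ has children $P_1,P_2$ and $S_P:=V_{P_1}\cap V_{P_2}$, then $V_P=V_{P_1}\cup V_{P_2}$, the set $E_P$ is the disjoint union of $E_{P_1}$ and $E_{P_2}$, and $T_{P_i}=(T_P\cap V_{P_i})\cup S_P$;
\item[(iii)] with $K_P:=V_P$ for leaves and $K_P:=T_P\cup S_P$ otherwise, $\sum_P(1+|K_P|^2)=O(n\log^3n)$.
\end{itemize}
\end{lemma}

This is a variant of standard constructions, and we prove it in Appendix~\ref{app}. By (ii) and induction, every edge at a vertex of $V_P\setminus T_P$ belongs to $E_P$.

Let $A_P$ be the matrix on $V_P$ defined as in \eqref{eq:A}, using the edges in $E_P$ and the weights $q_x$ with $x\in V_P\setminus T_P$. Then $0\preceq A_P\preceq\Id$, and $A_P$ agrees with $A$ in the rows indexed by $V_P\setminus T_P$. Let $\Lambda_P$ and $M_P$ be the Schur complements of $A_P$ onto $T_P$ and $K_P$. Write $T=T_P$, $K=K_P$, $F=K\setminus T$ and $M=M_P$. For a leaf, $M=A_P$. Otherwise, extending matrices by zero,
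\begin{equation}\label{eq:merge}
M=\Lambda_{P_1}+\Lambda_{P_2}+\diag(q\mathbf 1_F).
\end{equation}
In both cases
\begin{equation}\label{eq:up}
\Lambda_P=M_{TT}-M_{TF}M_{FF}^{-1}M_{FT}.
\end{equation}
The matrix $M_{FF}$ is a Schur complement of a principal submatrix of $A$. Hence it has nonpositive off-diagonal entries and nonnegative row sums, and
\begin{equation}\label{eq:bounds}
\|\Lambda_P\|\le1,\qquad\|M\|\le1,\qquad\|M_{FF}^{-1}\|\le\kappa .
\end{equation}

Put $G=A^{-1}$. After $V_P\setminus K$ is eliminated from $A$, the rows indexed by $F$ are $(M_{FF},M_{FT},0)$, and the inverse of the reduced matrix is a submatrix of $G$. This gives the familiar recursion \cite{ET}
\begin{equation}\label{eq:down}
G_{KK}=\begin{pmatrix}M_{FF}^{-1}&0\\0&0\end{pmatrix}+YG_{TT}Y^{\top},\qquad
Y=\begin{pmatrix}-M_{FF}^{-1}M_{FT}\\ \Id\end{pmatrix}.
\end{equation}
Dense evaluation of \eqref{eq:up} and \eqref{eq:down} costs $O(|K|^3)$ operations. By Lemma~\ref{lem:tree}(iii), it suffices to reduce this to $|K|^2$ times logarithmic factors.

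\section{Analysis of the local Schur complements}\label{sec-3}\label{sec:3}
\subsection{Local approximation error estimates}
Fix a subdomain $P$ with terminals $T$. In this subsection $p$ is any matrix on $V_P$ with $p(x,y)\ge0$, $\sum_yp(x,y)\le1$, and $p(x,y)=0$ unless $xy\in E_P$. Let $(\xi_t)$ be the Markov chain with these transition probabilities. With the remaining probability it jumps to a cemetery state, where all functions vanish. Let $\tau$ be the first time $t\ge1$ with $\xi_t\in T$, and set
\[
H(x,y)=\Prob_x(\tau<\infty,\ \xi_\tau=y),\qquad x,y\in T .
\]
The harmonic extension $u$ of a function $f$ on $T$ is given by $u=f$ on $T$ and $u(z)=\mathbb E_z[f(\xi_\tau);\tau<\infty]$ for $z\notin T$. It satisfies $(Hf)(x)=\sum_zp(x,z)u(z)$.

For the model problem, take $p(x,y)=-(A_P)_{xy}/(A_P)_{xx}$ for $x\ne y$, with $p(x,\cdot)=0$ if $(A_P)_{xx}=0$. Then
\begin{equation}\label{eq:LH}
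\Lambda_P=\Delta(\Id-H),\qquad\Delta=\diag\big((A_P)_{xx}\big)_{x\in T},\qquad\|\Delta\|\le1 .
\end{equation}

For $I,J\subset T$, the block $H_{IJ}$ transfers boundary data on $J$ to the response on $I$. We measure it by the linear widths
\[
d_r(I,J)=\min\big\{\|H_{IJ}-B\|_{\ell^\infty\to\ell^\infty}:\ \operatorname{rank}B\le r\big\},
\]
which dominate the Kolmogorov widths of the image of the unit ball.

\begin{theorem}\label{thm:width}
Let $m\ge1$ be an integer.
\begin{itemize}
\item[(i)] If $I_1<I_2<J_1<J_2$ are subsets of one hole and $J_1,J_2$ are intervals, then
\[
\min_{\nu=1,2}d_{2m-1}(I_\nu,J_\nu)\le8m^2\,2^{-m/2}.
\]
\item[(ii)] Let $I_1<I_2<I_3<I_4$ be subsets of one hole. Let $J',J''$ be disjoint intervals, of any holes, that do not meet $I_1\cup\dots\cup I_4$. With $J_1=J_3=J'$ and $J_2=J_4=J''$,
\[
\min_{1\le\nu\le4}d_{2m-1}(I_\nu,J_\nu)\le16m^2\,2^{-m/8}.
\]
\end{itemize}
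\end{theorem}

\begin{remark}
For a square, part (i) says that the left--right transfer or the top--bottom transfer has $\varepsilon$-rank $O(\log(1/\varepsilon))$, whatever the coefficient. Since $p$ need not be reversible, this includes monotone planar schemes for convection--diffusion at any P\'eclet number. Part (ii) is the form needed for subdomains with several holes.
\end{remark}

\begin{remark}
The minimum cannot be dropped. For $N$ disjoint wires from left to right, the transfer operator is a multiple of the identity of order $N$. Two such families that pass over each other without contact show that planarity is also needed.
\end{remark}

The proof has three steps. A large width produces an alternating function, such a function produces many disjoint channels, and channels in one direction act as layers for those in the other. Planarity enters only through the following lemma. Join consecutive vertices of each hole by \emph{auxiliary edges}, so that every interval becomes connected.

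\begin{lemma}\label{lem:cross}
Let $x_1<x_2<x_3<x_4$ belong to one hole. Let $C$ and $C'$ be connected subgraphs of $P$ with its auxiliary edges. If $x_1,x_3\in C$ and $x_2,x_4\in C'$, then $C$ and $C'$ have a common vertex.
\end{lemma}
\begin{proof}
An auxiliary edge can be drawn alongside the two consecutive edges that join its ends to $z_\alpha$. So all auxiliary edges can be added to the embedding of $P^+$. Let $z$ be the added vertex of the given hole. A path in $C$ from $x_1$ to $x_3$, together with the edges $zx_1$ and $zx_3$, is a Jordan curve. The edges $zx_2$ and $zx_4$ leave $z$ on opposite sides of this curve. Hence a path in $C'$ from $x_2$ to $x_4$ meets the curve, necessarily at a vertex other than $z$.
\end{proof}

\begin{lemma}\label{lem:alt}
Suppose that $d_r(I,J)>0$, where $I$ is a subset of a hole. Then there are $x_1<\dots<x_{r+1}$ in $I$ and $f$ supported in $J$, with $\|f\|_\infty\le1$, such that
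\[
(-1)^{i+1}(Hf)(x_i)\ge(r+1)^{-2}d_r(I,J),\qquad i=1,\dots,r+1 .
\]
\end{lemma}
\begin{proof}
Let $v_s$ be the maximum of $|\det[(Hf_j)(x_i)]_{i,j\le s}|$ over $x_i\in I$ and $f_j$ in the unit ball of $\ell^\infty(J)$, and put $v_0=1$. Since $H_{IJ}$ has rank greater than $r$, both $v_r$ and $v_{r+1}$ are positive.

Take maximizers for $v_r$, and let $Bf$ be the element of $\operatorname{span}\{H_{IJ}f_j\}$ that interpolates $H_{IJ}f$ at the points $x_i$. Then $B$ is linear and has rank at most $r$. The value $(H_{IJ}f-Bf)(x)$ is the determinant of order $r+1$ obtained by appending $x$ and $f$, divided by the determinant of order $r$. Therefore $d_r(I,J)\le v_{r+1}/v_r$.

Now take maximizers for $v_{r+1}$, with the points in increasing order. By Cramer's rule, the inverse of $[(Hf_j)(x_i)]$ has entries of modulus at most $v_r/v_{r+1}$. So some combination $g=\sum_ja_jf_j$ with $\sum_j|a_j|\le(r+1)^2v_r/v_{r+1}$ satisfies $(Hg)(x_i)=(-1)^{i+1}$ for all $i$. Normalizing $g$ proves the claim.
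\end{proof}

Let $x\in T$, $J\subset T$ and $U\subset V_P\setminus T$. An \emph{excursion from $x$ through $U$ to $J$} is a walk in $P$ that starts at $x$, ends in $J$, and has all its intermediate vertices (possibly none) in $U$. We call $(x,U)$ an \emph{$\eta$-channel to $J$} if, for the chain started at $x$, the walk $\xi_0,\dots,\xi_\tau$ is such an excursion with probability at least $\eta$.

\begin{lemma}\label{lem:chan}
Let $I$ be a subset of a hole, and let $J$ be an interval disjoint from $I$. Suppose that $\eta:=(2m)^{-2}d_{2m-1}(I,J)>0$. Then there are $m$ $\eta$-channels to $J$ that start in $I$ and whose sets $U$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Take $x_1<\dots<x_{2m}$ and $f$ from Lemma~\ref{lem:alt}, and let $u$ be the harmonic extension of $f$. Let $U_i$ be the union of those connected components of $\{z\notin T:(-1)^{i+1}u(z)>0\}$ that contain a neighbour of $x_i$.

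Start the chain at $x_i$ and stop it at the first time $t\ge1$ with $\xi_t\notin U_i$. At the stopping position we have $(-1)^{i+1}u\le0$, unless that position is in $J$, where $|u|\le1$. If the chain never stops, then $\tau=\infty$. By the strong Markov property,
\[
\eta\le(-1)^{i+1}(Hf)(x_i)\le\Prob_{x_i}(\text{the chain stops in }J).
\]
Thus $(x_i,U_i)$ is an $\eta$-channel to $J$.

Suppose that $U_i\cap U_j\ne\emptyset$ for odd $i<j$. Then $x_i$ and $x_j$ are joined by a path $C$ whose intermediate vertices are non-terminals with $u>0$. Let $C'$ consist of the interval $J$ and of excursions to $J$ from $x_{i+1}$ through $U_{i+1}$ and from $x_{j+1}$ through $U_{j+1}$. It is connected, and $u<0$ at its non-terminal vertices. So $C$ and $C'$ are disjoint, which contradicts Lemma~\ref{lem:cross}. The channels with odd index are therefore as required.
\end{proof}

The next lemma takes the place of the Caccioppoli inequality and its iteration in \cite{MAS}. Let $U,U'\subset V_P\setminus T$ and $z\in U\cap U'$. Let $\pi(z;U,U')$ be the probability that the chain started at $z$ has its first position outside $U\cap U'$ in $U\setminus U'$. We say that $z$ is \emph{hard for $U$ against $U'$} if $\pi(z;U,U')\le1/2$. Since
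\begin{equation}\label{eq:half}
\pi(z;U,U')+\pi(z;U',U)\le1,
\end{equation}
every $z\in U\cap U'$ is hard for $U$ against $U'$, or hard for $U'$ against $U$.

\begin{lemma}\label{lem:iter}
Let $U,U_1',\dots,U_m'\subset V_P\setminus T$, with the $U_j'$ pairwise disjoint. Let $x\in T$ and let $b\ge1$ be an integer. Consider the event that $\xi_0,\dots,\xi_\tau$ is an excursion through $U$ which, for at least $b$ different indices $j$, visits a vertex that is hard for $U$ against $U_j'$. Under $\Prob_x$, this event has probability at most $2^{1-b}$.
\end{lemma}
\begin{proof}
Give a vertex the label $j$ if it is hard for $U$ against $U_j'$. By disjointness, a vertex has at most one label. Let $\theta_1$ be the first time at which the chain is at a labelled vertex. Let $\theta_{s+1}$ be the first time after $\theta_s$ at which it is at a vertex whose label differs from that of $\xi_{\theta_s}$. Put
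\[
\mathcal E_s=\{\theta_s<\infty\text{ and }\xi_t\in U\text{ for }1\le t\le\theta_s\}.
\]
Suppose that $\mathcal E_{s+1}$ occurs and that $\xi_{\theta_s}$ has the label $j$. Then after time $\theta_s$ the chain leaves $U_j'$ while it remains in $U$. The strong Markov property gives $\Prob_x(\mathcal E_{s+1})\le\frac12\Prob_x(\mathcal E_s)$. The event in the statement is contained in $\mathcal E_b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $\mu$ be the minimum in question, assume $\mu>0$, and put $\eta=\mu/(2m)^2\le1$. For each $\nu$, Lemma~\ref{lem:chan} gives $\eta$-channels $(x_i^\nu,U_i^\nu)$ to $J_\nu$, $i=1,\dots,m$, with $x_i^\nu\in I_\nu$ and pairwise disjoint sets $U_1^\nu,\dots,U_m^\nu$. We call this the $\nu$th family. Two families are \emph{opposite} if their indices have different parity.

Choose the integer $b$ such that
\[
2^{1-b}<\eta\le2^{2-b}\quad\text{in case (i)},\qquad 2^{2-b}<\eta\le2^{3-b}\quad\text{in case (ii)}.
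\]
Each family has one opposite family in case (i) and two in case (ii). By Lemma~\ref{lem:iter} and a union bound, each channel contains an excursion $\gamma_i^\nu$ to $J_\nu$ with the following property: for each opposite family $\nu'$, it visits vertices that are hard for $U_i^\nu$ against $U_j^{\nu'}$ for at most $b-1$ indices $j$.

Let $\nu,\nu'$ be opposite. A common vertex of $\gamma_i^\nu$ and $\gamma_j^{\nu'}$ is not a terminal, because the endpoints of the two excursions are different. It therefore lies in $U_i^\nu\cap U_j^{\nu'}$. By \eqref{eq:half}, it is hard for one of these sets against the other. Consequently
\begin{equation}\label{eq:count}
\#\{(i,j):\gamma_i^\nu\text{ meets }\gamma_j^{\nu'}\}\le2m(b-1).
\end{equation}

In case (i), every $\gamma_i^1$ meets every $\gamma_j^2$ by Lemma~\ref{lem:cross}. Hence $m^2\le2m(b-1)$. This gives $\eta\le2\cdot2^{-m/2}$, which is the first estimate.

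In case (ii), fix $(i_1,\dots,i_4)\in\{1,\dots,m\}^4$ and apply Lemma~\ref{lem:cross} to
\[
C=\gamma_{i_1}^1\cup J'\cup\gamma_{i_3}^3,\qquad C'=\gamma_{i_2}^2\cup J''\cup\gamma_{i_4}^4 .
\]
These subgraphs have no common terminal. So two of the four excursions, belonging to opposite families, meet. There are four pairs of opposite families, and each pair of excursions occurs in $m^2$ quadruples. Thus \eqref{eq:count} yields $m^4\le4\cdot2m(b-1)\cdot m^2$, that is, $b-1\ge m/8$. Hence $\eta\le4\cdot2^{-m/8}$, which is the second estimate.
\end{proof}

\subsection{Compression}
Theorem~\ref{thm:width} does not say which block is compressible. We now show that the compressible blocks can be found from a perturbed copy of $\Lambda_P$, and that they cover almost all of the matrix.

\begin{proposition}\label{prop:comp}
Let $P$ be a subdomain from Lemma~\ref{lem:tree} with $k\ge1$ terminals in $h$ holes. Let $0<\delta\le1/8$ and $L=\log(2k/\delta)$. Suppose that a symmetric matrix $\widetilde\Lambda$ with $\|\widetilde\Lambda-\Lambda_P\|\le\delta$ is given entry by entry. Then $O(k^2L^3)$ deterministic operations produce a symmetric matrix $\widehat\Lambda$ with
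\[
\max_{x,y}|\widehat\Lambda_{xy}-\widetilde\Lambda_{xy}|\le4\delta,
\]
in a form that can be stored and applied to a vector in $O(k(h+L)L^3)$ operations.
\end{proposition}
\begin{proof}
\emph{Step 1: a rank test.} Choose $m=O(L)$ with $16\sqrt k\,m^22^{-m/8}\le\delta$. Put $r=2m-1$ and $R=r\lceil\log_2(1/\delta)\rceil=O(L^2)$. Given disjoint sets $I,J\subset T_P$, run Gaussian elimination with complete pivoting on $\widetilde\Lambda_{IJ}$, and stop as soon as no remaining entry exceeds $4\delta$ in modulus. The block \emph{passes} if this happens after fewer than $R$ pivots. Otherwise we abandon the elimination. The test costs $O(R|I||J|)$ operations. For a passing block it returns a factored matrix of rank less than $R$ with entrywise error at most $4\delta$.

We claim that the block passes whenever $d_r(I,J)\le16m^22^{-m/8}$. Indeed, by \eqref{eq:LH} the singular value $s_{r+1}$ of $(\Lambda_P)_{IJ}$ is then at most $\sqrt k\,d_r(I,J)\le\delta$. So $\widetilde\Lambda_{IJ}$ has $s_1\le2$ and $s_{r+1}\le2\delta$, and each of its minors of order $R$ has modulus at most $2^r(2\delta)^{R-r}$. If there were $R$ pivots, one such minor would exceed $(4\delta)^R$ in modulus. This would give $2^R<\delta^{-r}$, contrary to the choice of $R$.

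\emph{Step 2: one block.} Let $I$ be a nonempty subset of a hole, and let $J$ be an interval disjoint from $I$. If $|J|=1$, store the column. Otherwise halve $J$ into intervals $J'$ and $J''$. Call a set $I'\subset I$ \emph{light} if $I'\times J'$ or $I'\times J''$ passes. The empty set is light. By Theorem~\ref{thm:width}(ii) and Step 1,
\begin{equation}\label{eq:light}
\text{among any four subsets }I_1<I_2<I_3<I_4\text{ of }I,\text{ at least one is light.}
\end{equation}

If $I$ is light, it forms a single group. If not, bisection finds with $O(\log k)$ tests a light initial segment that ceases to be light when the next row is added. No monotonicity is needed here, since bisection only keeps one light length and one larger length that is not light. Make the segment a group, store the next row explicitly, remove both, and repeat with the remaining rows. By \eqref{eq:light}, the remainder is light after at most three removals. So $I$ splits into at most four light groups and at most three stored rows.

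For each group, store the low-rank approximation on one half of $J$ for which it passes, and assign the group to the other half. Let $I'$ and $I''$ be the sets of rows assigned to $J'$ and $J''$. Recurse on $I'\times J'$ and $I''\times J''$, omitting empty blocks.

The recursion has depth $O(\log k)$. At each depth, the row sets are pairwise disjoint, and so are the column sets. A call stores $O(R(|I|+|J|))$ numbers. Hence the whole block is stored and applied in $O(R(|I|+|J|)\log k)$ operations. The column sets halve at each step, so the construction costs $O(R|I||J|\log k)$ operations.

\emph{Step 3: the whole matrix.} Apply Step 2 to $T^\alpha\times T^\beta$ for all $\alpha<\beta$. Within a hole, split the hole into two intervals, apply Step 2 to their product, and continue recursively in both intervals. Store the diagonal, and define the remaining entries by symmetry. These blocks have total area at most $k^2$, and the sum of $|I|+|J|$ over them is $O(k(h+\log 2k))$. The stated bounds follow.
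\end{proof}

\begin{remark}
Declare instead that a block passes if $d_r(I,J)\le\varepsilon$, with $r=O(\log(1/\varepsilon))$, and treat both triangles of the matrix. The same partition then approximates $H$ entrywise to accuracy $\varepsilon\le1/2$ by $O(k(h+\log k)\log k\log(1/\varepsilon))$ numbers, for $k\ge2$. This holds for every $p$, with an absolute constant.
\end{remark}

\section{The compressed direct solver}\label{sec:4}
The solver evaluates \eqref{eq:up} and \eqref{eq:down} column by column. Compression makes multiplication by $M$ cheap, and a sparse preconditioner then makes multiplication by $M_{FF}^{-1}$ cheap. Fix the tolerances
\begin{equation}\label{eq:tol}
\Gamma=1000\,n\kappa^2,\qquad\delta_j=\varepsilon\,\Gamma^{-D-1-j},\qquad j=0,\dots,D .
\end{equation}

\emph{Upward pass.} At a leaf, compute $\widehat M=A_P$, $Z=M_{FF}^{-1}$ and $\widetilde\Lambda_P=\Lambda_P$ exactly. At any other subdomain $P$, of depth $j$, proceed as follows.
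\begin{enumerate}
\item Compress $\widetilde\Lambda_{P_1}$ and $\widetilde\Lambda_{P_2}$ by Proposition~\ref{prop:comp} with $\delta=\delta_{j+1}$. Insert the results into \eqref{eq:merge} to obtain $\widehat M$.
\item Construct an approximation $Z$ of $M_{FF}^{-1}$ by Lemma~\ref{lem:solve} below, with $\eta=10n\delta_{j+1}$.
\item Compute the dense matrix $\widetilde\Lambda_P=\widehat M_{TT}-\widehat M_{TF}Z\widehat M_{FT}$.
\end{enumerate}

\emph{Downward pass.} Starting from the root, where $T=\emptyset$, compute the dense matrix $\widetilde G_{KK}$ from \eqref{eq:down}, with $Z$ in place of $M_{FF}^{-1}$ and $\widehat M$ in place of $M$. For $G_{TT}$, use the corresponding submatrix of the result of the parent. Output the entries obtained at the leaves.

\subsection{Technical tools}
We use one result on sparsification. A matrix as in the next lemma is a graph Laplacian on $k+1$ vertices with one vertex removed. The lemma follows by first reducing the graph to $O(k\log k)$ edges \cite{SS} and then computing an approximate sparse Cholesky factorization \cite{KS}.

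\begin{lemma}[\cite{SS,KS}]\label{lem:pre}
Let $0<\eta\le1/2$. Let $N$ be a symmetric matrix of order $k$ with entries of modulus at most $2$, off-diagonal entries at most $-\eta$, and row sums at least $\eta$. In $O(k^2\log^c(k/\eta))$ expected operations one can construct a symmetric operator $B$ that is applied in $O(k\log^c(k/\eta))$ operations and that satisfies $\frac12N^{-1}\preceq B\preceq\frac32N^{-1}$ with probability bounded below by an absolute positive constant.
\end{lemma}

\begin{lemma}\label{lem:solve}
Let $k=|K|$ and $0<\eta\le(100n\kappa)^{-1}$. Suppose that $\widehat M$ is symmetric, satisfies $\|\widehat M-M\|\le\eta$, and can be applied in $t\ge k$ operations. In $O(kt\log^c(1/\eta))$ expected operations one can construct a symmetric operator $Z$ that is applied in $O(t\log^c(1/\eta))$ operations and always satisfies
\[
\|Z-M_{FF}^{-1}\|\le4\kappa^2\eta .
\]
\end{lemma}
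\begin{proof}
We may assume $F\neq\emptyset$. Compute the entries of $Q=\widehat M_{FF}$ by at most $k$ applications of $\widehat M$, and define
\[
N_{xy}=\min\{Q_{xy},-\eta\}\quad(x\ne y),\qquad N_{xx}=Q_{xx}+(|F|+1)\eta .
\]
Recall that $M_{FF}$ has nonpositive off-diagonal entries and nonnegative row sums. Hence $|N_{xy}-M_{xy}|\le\eta$ for $x\ne y$, the row sums of $N$ are at least $\eta$, and $\|N-M_{FF}\|\le3n\eta$. In particular, Lemma~\ref{lem:pre} applies to $N$. By \eqref{eq:bounds}, we have $0.96N\preceq Q\preceq1.05N$ and $\|Q^{-1}\|\le2\kappa$.

Take $B$ from Lemma~\ref{lem:pre} and put $Z=\sum_{i<s}(\Id-BQ)^iB$. This operator is symmetric, and $\Id-ZQ=(\Id-BQ)^s$. If $B$ satisfies the bounds of Lemma~\ref{lem:pre}, then the symmetric matrix $Q^{1/2}(\Id-BQ)Q^{-1/2}$ has norm at most $2/3$. Thus $\|\Id-ZQ\|\le2\sqrt\kappa\,(2/3)^s$. For a suitable $s=O(\log(1/\eta))$, the Frobenius norm of $\Id-ZQ$ is then at most $\eta$.

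We check this last inequality by at most $k$ applications of $Z$, and we draw a new $B$ if it fails. The expected number of draws is bounded. An accepted $Z$ satisfies $\|Z-Q^{-1}\|\le2\kappa\eta$, and $\|Q^{-1}-M_{FF}^{-1}\|\le2\kappa^2\eta$.
\end{proof}

\section{Error and complexity analysis of the solver}\label{sec:5}
\subsection{Entries of the inverse}
Let $\widetilde Y$ be the matrix $Y$ of \eqref{eq:down} formed with $Z$ and $\widehat M$.

\begin{lemma}\label{lem:err}
At every subdomain $P$ of depth $j$,
\begin{equation}\label{eq:errup}
\max\big\{\|\widetilde\Lambda_P-\Lambda_P\|,\ \|Z-M_{FF}^{-1}\|,\ \|\widetilde Y-Y\|\big\}\le\delta_j ,
\end{equation}
and $\|\widetilde G_{KK}-G_{KK}\|\le\varepsilon$.
\end{lemma}
\begin{proof}
We prove \eqref{eq:errup} by induction from the leaves, where all three errors vanish. If it holds at the children of $P$, then Proposition~\ref{prop:comp} applies and gives $\|\widehat\Lambda_{P_i}-\Lambda_{P_i}\|\le(1+4n)\delta_{j+1}$. Hence
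\[
\|\widehat M-M\|\le\eta=10n\delta_{j+1}=\frac{\delta_j}{100\kappa^2}\le\frac1{100n\kappa},
\]
and Lemma~\ref{lem:solve} applies. In particular, $\|\widehat M\|\le2$ and $\|Z\|\le2\kappa$. Replacing one factor at a time and using \eqref{eq:bounds}, we obtain
\[
\|\widetilde Y-Y\|\le8\kappa^2\eta+\kappa\eta,\qquad
\|\widetilde\Lambda_P-\Lambda_P\|\le\eta+4\kappa\eta+8\kappa^2\eta+\kappa\eta .
\]
All three errors are thus at most $14\kappa^2\eta\le\delta_j$.

For the downward pass, let $e_j$ be the largest value of $\|\widetilde G_{KK}-G_{KK}\|$ at depth $j$, and put $e_{-1}=0$. We have $\|G\|\le\kappa$, $\|Y\|\le2\kappa$ and $\|\widetilde Y\|\le3\kappa$. Moreover,
\[
\widetilde Y\widetilde G_{TT}\widetilde Y^\top-YG_{TT}Y^\top
=\widetilde Y(\widetilde G_{TT}-G_{TT})\widetilde Y^\top+(\widetilde Y-Y)G_{TT}\widetilde Y^\top+YG_{TT}(\widetilde Y-Y)^\top .
\]
Together with \eqref{eq:errup}, this gives $e_j\le9\kappa^2e_{j-1}+6\kappa^2\delta_0$. Therefore
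\[
e_j\le(15\kappa^2)^{j+1}\delta_0\le\Gamma^{D+1}\delta_0=\varepsilon .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for the entries of $A^{-1}$]
Every vertex and every edge belongs to a leaf, where $K_P=V_P$. So the output contains all required entries, and Lemma~\ref{lem:err} gives their accuracy.

For the cost, put $\ell=\log(1/\delta_D)=O(\log^2(n\kappa/\varepsilon))$. A leaf costs $O(1)$. Consider any other subdomain, and let $k=|K_P|$. Its children have at most $k$ terminals, in $O(\log n)$ holes. By Proposition~\ref{prop:comp} and Lemma~\ref{lem:solve}, the operators $\widehat M$ and $Z$ are constructed in $O(k^2\ell^c)$ expected operations, and each is applied in $O(k\ell^c)$ operations. The same then holds for $\widetilde Y$.

The dense matrices $\widetilde\Lambda_P$ and $Z$ take $O(k)$ such applications. So does $\widetilde Y\widetilde G_{TT}\widetilde Y^\top$: apply $\widetilde Y$ to the columns of $\widetilde G_{TT}$, transpose the result, and apply $\widetilde Y$ again. By Lemma~\ref{lem:tree}(iii), the total expected cost is $O(n\ell^c\log^3n)$.
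\end{proof}

\subsection{The determinant}
\begin{proof}[Proof of Theorem~\ref{thm:main} for $\log\det A$]
For $\lambda\in[\kappa^{-1},1]$,
\[
\log\lambda=\int_{\mathbb R}g_\lambda(s)\,ds,\qquad
g_\lambda(s)=\frac{e^s}{1+e^s}-\frac{e^s}{\lambda+e^s}=\frac{(\lambda-1)e^s}{(1+e^s)(\lambda+e^s)} .
\]
In the strip $|\operatorname{Im}s|\le\pi/2$ we have $\operatorname{Re}e^s\ge0$. There $g_\lambda$ is analytic, and $|g_\lambda(s)|\le\min\{\kappa e^{\operatorname{Re}s},e^{-\operatorname{Re}s}\}$. The integral of $|g_\lambda|$ along each horizontal line in the strip is thus at most $2\sqrt\kappa$. By the standard estimate for such integrands \cite[Theorem 5.1]{TW}, the trapezoidal rule with step $\rho$ has error at most $4\sqrt\kappa/(e^{\pi^2/\rho}-1)$.

Let $L=C\log(n\kappa/\varepsilon)$ with a large absolute constant $C$. Take $\rho=1/L$, and keep only the $O(L^2)$ nodes $i\rho$ with $|i\rho|\le L$. The total error is then at most $\varepsilon/(2n)$, uniformly in $\lambda$. Put $t_i=e^{i\rho}$ and $A_i=(A+t_i\Id)/(1+t_i)$. Summing over the eigenvalues of $A$ gives
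\[
\Big|\log\det A-\rho\sum_{|i\rho|\le L}\frac{t_i}{1+t_i}\big(n-\tr A_i^{-1}\big)\Big|\le\frac\varepsilon2 .
\]
Each $A_i$ has the form \eqref{eq:A} and satisfies Assumption~\ref{ass} with the same $\kappa$. The quadrature weights sum to at most $3L$. It therefore suffices to compute the diagonal of each $A_i^{-1}$ with accuracy $\varepsilon/(6Ln)$, which the first part of the theorem allows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
Delete the row and column of one vertex from the graph Laplacian. The resulting matrix $A_0$ has the form \eqref{eq:A}. If $f$ vanishes at the deleted vertex, then the Cauchy--Schwarz inequality along a path gives $f(x)^2\le n\,f^\top A_0f$ for every $x$. Hence the eigenvalues of $A_0$ lie in $[n^{-2},2nW]$, and $A_0/(2nW)$ satisfies Assumption~\ref{ass} with $\kappa=2n^3W$.

By Kirchhoff's theorem, $\det A_0$ is the weighted number of spanning trees. The effective resistance of an edge $xy$ is $(A_0^{-1})_{xx}+(A_0^{-1})_{yy}-2(A_0^{-1})_{xy}$, where entries involving the deleted vertex are read as zero. It is at least $1/(nW)$. So Theorem~\ref{thm:main} with accuracy $\varepsilon/10$ gives both claims.
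\end{proof}

\section{Summary and future work}\label{sec:6}
With layers chosen from nodal domains, the iteration argument for local approximation spaces becomes independent of the coefficients in two dimensions. It gives a dichotomy for the widths of crossing transfer operators and a computable block low-rank structure for planar Schur complements. As a result, determinants and selected entries of the inverse can be computed to high accuracy at nearly linear cost.

Two directions remain open. The first is practical. Our analysis assumes exact arithmetic, the logarithmic exponent is large, and we report no numerical experiments. The second concerns the class of matrices. Theorem~\ref{thm:width} needs no symmetry, but the preconditioner of Lemma~\ref{lem:pre} does, so we have not proved Theorem~\ref{thm:main} for convection--diffusion problems. Indefinite problems and elliptic systems lack the maximum principle on which Section~\ref{sec:3} rests, and they will need a different argument.

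\appendix
\section{Proof of Lemma~\ref{lem:tree}}\label{app}
We use Miller's theorem \cite{Miller}. In an embedded maximal planar graph with $N\ge4$ vertices and nonnegative vertex weights, one can find in $O(N)$ operations a simple cycle of length $O(\sqrt N)$ such that each of the two open regions it bounds carries at most $2/3$ of the total weight. Planar embeddings and triangulations can also be computed in linear time; see \cite{HT,KMS}.

Let $n_0$ be a large constant. A subdomain with $|V_P|\le n_0$ is a leaf. Otherwise, embed $P^+$, which has at most $2|V_P|$ vertices, and add edges until it is maximal planar. Give weight one to the vertices of $V_P$ and weight zero to the $z_\alpha$, and let $C$ be Miller's cycle. Let $V_{P_1}$ and $V_{P_2}$ consist of the vertices of $V_P$ in the two closed regions, so that $S_P=V_P\cap C$. Assign each edge of $P$ to one closed region that contains it. The holes of $P_i$ are the nonempty sets among $S_P$ and $(T^\alpha\cap V_{P_i})\setminus S_P$.

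We check that $P_i^+$ is planar. If $T^\alpha$ has a vertex in the $i$th open region, then the edge from that vertex to $z_\alpha$ lies in the $i$th closed region. So $P_i$, together with the added vertices of its old holes, is drawn in this closed region. The added vertex for $S_P$ can be placed in the other open region. This proves (ii), and the number of holes grows by at most one in each step.

We have $|S_P|\le c|V_P|^{1/2}$. For large $n_0$ this gives $|V_{P_i}|\le\frac34|V_P|$. Hence $D=O(\log n)$, and (i) follows. Moreover,
\[
|V_{P_1}|+|V_{P_2}|\le(1+c|V_P|^{-1/2})|V_P| .
\]
Let $\beta_P$ be the product of the factors $1+c|V_Q|^{-1/2}$ over the proper ancestors $Q$ of $P$. Since sizes decrease geometrically along each branch, $\beta_P=O(1)$. By induction on the depth, the sum of $|V_P|/\beta_P$ over the subdomains of any one depth is at most $n$. Thus $\sum_P|V_P|=O(n\log n)$. This bounds the cost of the construction, the number of subdomains, and $\sum_P|S_P|^2$.

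It remains to bound $\sum_P|T_P|^2$. Each hole of $P$ descends from the separator $S_Q$ of a proper ancestor $Q$. Denote it by $T_P^Q$, and let $T_P^Q=\emptyset$ if there is no such hole. A vertex of $S_Q$ passes to both children of $Q$. After that it passes to exactly one child at each step, until it enters a later separator and changes its hole. So at each depth it belongs to at most two of the sets $T_P^Q$, and
\[
\sum_P|T_P^Q|^2\le2D|S_Q|^2 .
\]
By the Cauchy--Schwarz inequality,
\[
\sum_P|T_P|^2\le D\sum_Q\sum_P|T_P^Q|^2\le2D^2\sum_Q|S_Q|^2=O(n\log^3n),
\]
which proves (iii).\qed

\end{document}
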